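\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BX}{\mathbb{X}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\SA}{\mathsf{A}}
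\newcommand{\SB}{\mathsf{B}}
\newcommand{\SG}{\mathsf{G}}
\newcommand{\SM}{\mathsf{M}}
\newcommand{\SR}{\mathsf{R}}
\newcommand{\SY}{\mathsf{Y}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\oZ}{\mathring{Z}}
\newcommand{\ol}{\overline}
\newcommand{\af}{\mathrm{af}}
\newcommand{\bra}[1]{[\![#1]\!]}
\newcommand{\pra}[1]{(\!(#1)\!)}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}

\title[Ruijsenaars relations and the Springer resolution]{Quantum $K$-theoretic Ruijsenaars relations and positivity for the Springer resolution}
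\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple group $G$, we determine a one-parameter deformation of the equivariant quantum $K$-ring of each flag manifold of $G$. It is defined by the $\lambda_y$-class of the logarithmic cotangent bundle of the space of rational curves. For $G/B$, its quantum difference equation is the affine $q$KZ equation, and its defining relations are the Ruijsenaars--Macdonald Hamiltonians of the dual root system. An explicit pushforward gives the rings of the partial flag manifolds. The cohomological limit for $G/B$ is the quantum cohomology of the Springer resolution $T^{\ast}(G/B)$. We deduce that the quantum structure constants of $T^{\ast}(G/B)$ in the stable basis are signed Euler characteristics of spaces of rational curves, and we prove that they are nonnegative.
\end{abstract}

\maketitle

\section{Introduction}

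Let $X$ be a flag manifold of a simple complex group $G$ with maximal torus $T$. The \emph{quantum $K$-ring} $QK_T(X)$ of Givental \cite{Gi} and Lee \cite{Lee} is built from Euler characteristics of sheaves on spaces of rational curves in $X$. Its relations deform the Whitney formula for the classes $\lambda_y(\mathcal{E})=\sum_k y^k[\bigwedge^k\mathcal{E}]$. They were described in type $A$ in \cite{MNS,GMSXZZ,HK}, and in type $C$ by Kouno and Naito \cite{KN} and Kouno \cite{Ko}. One relation for each minuscule weight was found in \cite{BHIKY}. As Givental and Lee \cite{GL} anticipated, these relations are of relativistic Toda type.

In type $A$ they are limits of relations with one more parameter. The cotangent bundle $T^{\ast}X$ is then a quiver variety, so it has a quasimap theory \cite{Ok,OS}. Koroteev, Pushkar, Smirnov, and Zeitlin \cite{KPSZ} presented the resulting ring by the Hamiltonians of the Ruijsenaars system. In cohomology, the analogous theorem for the \emph{Springer resolution} $T^{\ast}(G/B)$ holds in all types, by Braverman, Maulik, and Okounkov \cite{BMO}. Quiver quasimaps are not available for general $G$. Liu \cite{Liu} tried to replace them by a twisted theory of stable maps, and concluded that flag manifolds probably require a further twist. Braverman, Finkelberg, and Shiraishi \cite{BFS} related Macdonald operators to $\chi_y$-genera of Laumon spaces, which again exist in type $A$.

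We obtain a $K$-theoretic counterpart of the theorem of \cite{BMO} in all types, and apply it to the Gromov--Witten invariants of $T^{\ast}(G/B)$. Let $\CM_d$ be the space of maps $\BP^1\to X$ of degree $d$. Take a smooth equivariant compactification $\ol{\CM}_d$ with normal crossing boundary $D$, to which the evaluation maps at $0,1,\infty$ extend. Set
\[
C(a,b,c):=\sum_d Q^d\,\chi\bigl(\ol{\CM}_d,\ \lambda_{-t}(\Omega^1(\log D))\otimes\ev_0^{\ast}a\otimes\ev_1^{\ast}b\otimes\ev_\infty^{\ast}c\bigr),
\]
and define a product $\star$ on $K_T(X)[t]\bra{Q}$ by $C(a\star b,1,c)=C(a,b,c)$. This gives a ring $QK_T^t(X)$ that specializes to $QK_T(X)$ at $t=0$ (Theorem~\ref{thm:ring}). The first two theorems determine it.

\begin{ithm}[$=$\,Theorem~\ref{thm:qKZ}\,$+$\,Theorem~\ref{thm:presentation}]\label{ithm:1}
For every $G$, the quantum difference equation of $QK_T^t(G/B)$ is Cherednik's affine $q$KZ equation. Moreover,
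\[
QK_T^t(G/B)\simeq\bigl(R(T)[t]\bra{Q}\bigr)[\sfp_1^{\pm1},\dots,\sfp_n^{\pm1}]\big/(H_1-\chi_1,\dots,H_n-\chi_n),
\]
where the $\chi_i$ are the fundamental characters of $G$ and the $H_i$ are the classical Ruijsenaars--Macdonald Hamiltonians. The line bundles on $G/B$ correspond to the symbols of the Cherednik operators.
\end{ithm}

\begin{ithm}[$=$\,Theorem~\ref{thm:parabolic}]\label{ithm:2}
The product of $QK_T^t(G/B)$ is rational in $Q$. Let $\pr\colon G/B\to X$ be the projection to a partial flag manifold. After the Novikov variables of the fibers are set equal to $1$, a constant multiple of $a\mapsto\pr_{\ast}(\lambda_{-t}(\Omega^1_{\pr})\,a)$ is a surjective homomorphism for the products $\star$.
\end{ithm}

The third theorem concerns the usual quantum cohomology of $T^{\ast}(G/B)$, with the weight $\hbar$ of the fibers as a parameter.

\begin{ithm}[$=$\,Theorem~\ref{thm:Springer}]\label{ithm:3}
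The associated graded ring of $QK_T^t(G/B)$ is $QH^{\ast}_{T\times\BC^{\ast}}(T^{\ast}(G/B))$. Set the parameters of $T$ equal to $0$ and $\hbar=1$, and let $N_{u,v}^{w,d}$ be the structure constants in the stable basis. Let $\CU$ be the variety of $f\in\CM_d$ such that $f(0)$, $f(1)$, $f(\infty)$ lie in general translates of the cells $B^-uB/B$, $B^-vB/B$, $BwB/B$. Then
\[
N_{u,v}^{w,d}=(-1)^{\ell(u)+\ell(v)+\ell(w)}\chi_{\mathrm{top}}(\CU)\ \ge\ 0.
\]
\end{ithm}

In type $A$, the Hamiltonians in Theorem~\ref{ithm:1} are those of \cite{KPSZ}, up to normalization. This and Theorem~\ref{ithm:3} are the reasons for viewing $QK_T^t(G/B)$ as a quantum $K$-ring of the Springer resolution. We do not claim that it is the untwisted Givental--Lee ring of that variety. Theorem~\ref{ithm:2} is a $t$-analogue of a theorem of Kato \cite{Ka2}. The case $d=0$ of the positivity in Theorem~\ref{ithm:3} is due to Sch\"urmann, Simpson, and Wang \cite{SSW}.

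The proofs have three steps. First, localization on spaces of quasimaps produces commuting shift operators, which give quantum multiplication at $q=1$. This follows the pattern of \cite{GL,BF,IMT}. Second, we construct an action of the double affine Hecke algebra that commutes with the shift operators. It comes from a semi-infinite version of the recursion for motivic Chern classes in \cite{AMSS1}, and it realizes Lusztig's periodic module \cite{Lu1}. Kato \cite{Ka1} used the corresponding nil-Hecke action for $QK_T(G/B)$, and a cohomological action for cotangent bundles was constructed in \cite{CCCL}. Third, the commutation determines the shift operators up to scalars, an idea also used in \cite{OS}, and a limit in the equivariant parameters fixes the scalars. The positivity comes from divisor relations of the kind in \cite{LP}, together with the classical vanishing theorem for generic local systems of rank one. Twists of quantum $K$-theory by the ordinary cotangent bundle of the moduli space were studied in \cite{HK2}.

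Section~\ref{sec:prelim} collects the facts that we use about motivic Chern classes and Hecke algebras. Section~\ref{sec:results} contains the precise statements. In Section~\ref{sec:shift} we study the shift operators, with one proof postponed to Appendix~\ref{sec:appendix}. Section~\ref{sec:Hecke} constructs the Hecke action. Theorems~\ref{ithm:1} and \ref{ithm:2} are proved in Section~\ref{sec:proof}, and Theorem~\ref{ithm:3} in Section~\ref{sec:Springer}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Root systems and flag manifolds}
Let $G$ be simple and simply-connected, with opposite Borel subgroups $B$, $B^-$ and $T=B\cap B^-$. We write $\Delta^+$ for the roots of $B$, $\alpha_i$ and $\varpi_i$ ($i\in I$) for the simple roots and fundamental weights, and $\theta$ for the highest root. The weight lattice is $P$, the coroot lattice is $Q^\vee$, and the Weyl group is $W$. The half sums of the positive roots and coroots are $\rho$ and $\rho^\vee$. The $i$-th fundamental module $V_i$ has highest weight vector $v_i$ and character $\chi_i=\sum_\lambda m_{i,\lambda}\e^\lambda\in R(T)$.

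For $J\subset I$, let $X=G/P_J\subset\prod_{j\notin J}\BP(V_j)$, so that $J=\emptyset$ gives $G/B$. We identify $X^T$ with $W/W_J$, and write $Bw$ and $B^-w$ for the Schubert cells. For $\lambda\in P^J:=\bigoplus_{j\notin J}\BZ\varpi_j$, let $\CL_\lambda:=G\times_{P_J}\BC_\lambda=\CO_X(-\lambda)$. Its fiber at $w$ is $\e^{w\lambda}$. Let $U_e$ be the unipotent radical of the parabolic subgroup opposite to $P_J$. The group $U_w:=wU_ew^{-1}$ acts simply transitively on an open neighborhood of $w$.

For $d\in H_2(X)=Q^\vee/Q_J^\vee$, set
\[
d_j:=\pair{\varpi_j}{d},\qquad Q^d:=\prod_{j\notin J}Q_j^{d_j},\qquad |d|:=\pair{c_1(X)}{d}=\pair{2\rho-2\rho_J}{d}.
\]
For $\xi\in Q^\vee$, set $\tQ^\xi:=t^{\pair{\rho}{\xi}}Q^\xi$. For a ring $A$, we write $A\pra{Q}$ for $A\bra{Q}$ with all $Q_j$ inverted. Let $\tT:=T\times\BC^{\ast}$, with character lattice $P\oplus\BZ\delta$ and $q:=\e^\delta$. We use the fields
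\[
\BK:=\BQ(q,t^{1/2}),\qquad \BF:=\BK(\e^{\varpi_i}\mid i\in I),\qquad \BF_1:=\BQ(t^{1/2})(\e^{\varpi_i}\mid i\in I).
\]

\subsection{Logarithmic classes}
Varieties are quasi-projective and carry an action of $T$ or $\tT$, and $K(Y)$ is the Grothendieck group of equivariant coherent sheaves on $Y$. The \emph{motivic Chern class} (\cite{BSY}, \cite[\S4]{AMSS1}) assigns to each equivariant morphism $Z\to Y$ an element of $K(Y)[y]$. It is additive in $Z$, commutes with proper pushforward in $Y$, and equals $\lambda_y(\Omega^1_Y)$ if $Z=Y$ is smooth. We apply Grothendieck duality, put $y=-t^{-1}$, and call the result $\lc(Z\to Y)$. It is again additive and compatible with proper pushforward. For smooth $Y$ we have $\lc(Y\to Y)=t^{-\dim Y}\lambda_{-t}(\Omega^1_Y)$.

Let $Z$ be smooth. A \emph{good compactification of $Z$ over $Y$} is a smooth variety $\ol{Z}\supset Z$ with a proper extension $g\colon\ol{Z}\to Y$, such that $D=\ol{Z}\setminus Z$ is a simple normal crossing divisor. Equivariant ones exist by resolution of singularities. Inclusion--exclusion and the residue filtration give
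\begin{equation}\label{eq:log}
\lc(Z\to Y)=t^{-\dim Z}g_{\ast}\lambda_{-t}\bigl(\Omega^1_{\ol{Z}}(\log D)\bigr).
\end{equation}
It follows that $\lc$ commutes with exterior products and with restriction from $\tT$ to $T$. It also follows that, for a smooth morphism $\phi\colon Y'\to Y$ of relative dimension $r$,
\begin{equation}\label{eq:VRR}
\lc(Z\times_YY'\to Y')=t^{-r}\lambda_{-t}(\Omega^1_\phi)\,\phi^{\ast}\lc(Z\to Y).
\end{equation}
By additivity, $\lc$ is defined for constructible $Z$ and is unchanged by bijective morphisms over $Y$. For a linear action on $\BA^1$, we have $\lc(\BA^1\to\mathrm{pt})=t^{-1}$.

Let $o$ be an isolated $\tT$-fixed point of $Y$. Suppose that we are given $Z\to Y\times X^r$ and $a\in K_T(X^r)\otimes\BF$. Push $\lc(Z\to Y\times X^r)\cdot a$ forward to $K(Y)\otimes\BF=K(Y^{\tT})\otimes\BF$, and let $\loc_o(Z;a)\in\BF$ be the coefficient of $[\CO_o]$. We omit $a$ if $r=0$, and omit $o$ if it is the only fixed point. The localization theorem and \eqref{eq:VRR} give the following rules.
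\begin{itemize}
\item[(L1)] $\loc_o$ is unchanged by \'etale base change of $(Y,o)$, and by a locally closed embedding of $Y$ in a variety in which $o$ remains an isolated fixed point.
\item[(L2)] $\loc_o$ is multiplicative for products. Under a proper map of varieties with finitely many fixed points, the contributions of the fixed points in a fiber add.
\item[(L3)] $\loc_o$ is unchanged by an equivariant automorphism of $Y\times X^r$ over $Y$ that is the identity over $o$. Indeed, every localized class is pushed forward from $Y^{\tT}\times X^r$.
\end{itemize}
Set $\bc(x):=t^{1/2}(1-t^{-1}x)/(1-x)$. For a line of weight $\beta\ne0$, we have
\[
\kappa(\beta):=\loc(\BC_\beta)=t^{-1/2}\bc(\e^\beta),\qquad \kappa(\beta)+\kappa(-\beta)=1+t^{-1}.
\]

\subsection{The double affine Hecke algebra}\label{sec:DAHA}
We follow \cite[Chapters 2--4]{Mac}, in case (1.4.1) of that book, with Hecke parameter $t^{-1/2}$.

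Let $I_{\af}:=I\sqcup\{0\}$ and $\alpha_0:=\delta-\theta$. The affine Weyl group $W_{\af}=W\ltimes Q^\vee$ acts on $P\oplus\BZ\delta$, and hence on $\BF$. Its translations are $\st_\xi(\mu)=\mu-\pair{\mu}{\xi}\delta$. The elements
\[
T_i:=t^{-1/2}+\bc(\e^{\alpha_i})(s_i-1)\in\BF\rtimes W_{\af}\qquad(i\in I_{\af})
\]
satisfy the braid relations and $(T_i-t^{-1/2})(T_i+t^{1/2})=0$. Together with $\BK[P]$, they generate the \emph{double affine Hecke algebra} $\BH$. Set $Y^\xi:=T_{\st_\xi}$ for dominant $\xi$, and extend multiplicatively to $Q^\vee$. The products $\e^\lambda T_wY^\xi$ with $w\in W$ form a $\BK$-basis of $\BH$. Those with $\xi=0$ span a subalgebra $\CH$.

On the dual side, take $J=\emptyset$ and set $\tQ^\delta:=q$. The group $W':=W\ltimes P$ acts on $Q^\vee\oplus\BZ\delta$, with translations $\tau_\mu(\xi)=\xi+\pair{\mu}{\xi}\delta$. Thus $\tau_\mu Q^\xi=q^{\pair{\mu}{\xi}}Q^\xi$. The simple roots are $a_i:=\alpha_i^\vee$ for $i\in I$ and $a_0:=\delta-(\text{highest coroot})$, with reflections $s_i'$. Let $\CR\subset\BK\pra{Q}$ be the ring obtained from $\BK[\tQ^{\pm1}]$ by inverting all $1-c\,\tQ^{\alpha^\vee}$ with $c\in\BK$ and $\alpha\in\Delta^+$. In $\CD:=\CR\rtimes W'$, set
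\[
T_i':=t^{-1/2}+\bc(\tQ^{a_i})(s_i'-1).
\]
For a reduced expression $y=s'_{i_1}\cdots s'_{i_l}\pi$ with $\ell(\pi)=0$, set $T_y':=T'_{i_1}\cdots T'_{i_l}\pi$. The $T_y'$ form a $\BK$-basis of an affine Hecke algebra $\CH'$. By triangularity, $\CD=\CR\otimes_\BK\CH'$. The \emph{Cherednik operators} $\SY_\lambda\in\CH'$ are defined by $\SY_\lambda:=(T'_{\tau_{-\lambda}})^{-1}$ for dominant $\lambda$, extended multiplicatively to $P$.

We need two further facts. First, by Cherednik's duality theorem \cite[\S3.5, \S4.7]{Mac}, there is a $\BK$-linear anti-homomorphism
\begin{equation}\label{eq:duality}
\omega\colon\BH\to\CD,\qquad \e^\lambda\mapsto\SY_\lambda,\quad T_i\mapsto T_i'\ \ (i\in I),\quad Y^\xi\mapsto\tQ^{-\xi},
\end{equation}
and it maps $\CH$ bijectively onto $\CH'$. Second, for every $\lambda$ and every reduced expression $\tau_\lambda=s'_{i_1}\cdots s'_{i_l}\pi$, we have $\SY_\lambda=(T'_{i_1})^{\pm1}\cdots(T'_{i_l})^{\pm1}\pi$ for suitable signs \cite[\S3.2]{Mac}.

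Write $\SY_\lambda=\sum_{\mu\in P,\,w\in W}f_{\lambda,\mu,w}\,\tau_\mu w$, and set
\[
b_{\lambda,\mu}:=\sum_{w\in W}f_{\lambda,\mu,w},\qquad
\gamma_\mu:=t^{\pair{\mu}{\rho^\vee}}\prod_{\alpha\in\Delta^+}\frac{(t^{-1}\tQ^{\alpha^\vee};q)_{\pair{\mu}{\alpha^\vee}}}{(\tQ^{\alpha^\vee};q)_{\pair{\mu}{\alpha^\vee}}},
\]
where $(x;q)_m=(x;q)_\infty/(q^mx;q)_\infty$ for $m\in\BZ$. Then $\gamma_{\lambda+\mu}=\gamma_\lambda\tau_\lambda(\gamma_\mu)$. By the second fact, only elements below $\tau_\lambda$ in the Bruhat order occur in $\SY_\lambda$. Hence $b_{\lambda,\mu}=0$ unless $\mu$ is a weight of the irreducible module with extremal weight $\lambda$.

If $\lambda$ is dominant, then $\tau_\lambda$ is the shortest element of $\tau_\lambda W$. The roots $\beta_k:=s'_{i_1}\cdots s'_{i_{k-1}}a_{i_k}$ then run through the $\alpha^\vee+r\delta$ with $\alpha\in\Delta^+$ and $0\le r<\pair{\lambda}{\alpha^\vee}$. Therefore
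\begin{equation}\label{eq:leading}
b_{\lambda,\lambda}=\prod_{k=1}^l\bc(\tQ^{\beta_k})=\gamma_\lambda\qquad\text{for dominant $\lambda$}.
\end{equation}

\section{Ruijsenaars-type presentation of the deformed quantum $K$-ring}\label{sec:results}

\subsection{The ring and its shift operators}
Let $\BP:=\prod_{j\notin J}\BP(V_j[z,z^{-1}])$, where $z^rv$ has $\tT$-weight $\mathrm{wt}(v)+r\delta$. For $\lambda=\sum\lambda_j\varpi_j\in P^J$, we also write $\CL_\lambda$ for the line bundle $\boxtimes_j\CO(-\lambda_j)$ on $\BP$. For $\xi\in H_2(X)$ and $w\in X^T$, the point $z^\xi w:=([z^{\xi_j}wv_j])_j$ is an isolated fixed point. The fiber of $\CL_\lambda$ there is $q^{\pair{\lambda}{\xi}}\e^{w\lambda}$.

For $d\ge0$, the \emph{space of quasimaps} $\CQ_d\subset\BP$ consists of the tuples of polynomials $u_j$ of degree at most $d_j$ such that $([u_j(z)])_j\in X$ for general $z$. It is a projective variety, and its fixed points are the $z^kw$ with $0\le k\le d$. The space of maps $\CM_d$ is the open subset where each $u_j$ has degree $d_j$ and no zero. It is smooth and irreducible of dimension $\dim X+|d|$ (\cite{FP,KP}).

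Take a $G$-equivariant good compactification $\ol{\CM}_d$ over $\CQ_d\times X^3$, and set
\[
C_\lambda(a,b,c):=\sum_{d\ge0}Q^d\chi_T\bigl(\ol{\CM}_d,\ \lambda_{-t}(\Omega^1(\log D))\otimes\CL_\lambda\otimes\ev_0^{\ast}a\otimes\ev_1^{\ast}b\otimes\ev_\infty^{\ast}c\bigr),
\]
so that $C=C_0$. Define $\SG_\lambda(a,c)$ by the same formula without $\ev_1^{\ast}b$, using $\chi_{\tT}$ and a $(G\times\BC^{\ast})$-equivariant good compactification over $\CQ_d\times X^2$. By \eqref{eq:log}, neither form depends on the choices. We extend both forms linearly in $t$, $q$, and $Q$.

\begin{lem}\label{lem:def}
There is a unique bilinear product $\star$ on $K_T(X)[t]\bra{Q}$, and there are unique linear operators $\SM_\lambda$ on $K_T(X)[t,q^{\pm1}]\bra{Q}$, such that
\[
C(a\star b,1,c)=C(a,b,c),\qquad \SG_0(\SM_\lambda a,c)=\SG_\lambda(a,c).
\]
They preserve $G$-equivariant classes. Modulo $Q$, we have $a\star b\equiv ab$ and $\SM_\lambda a\equiv\CL_\lambda a$.
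\end{lem}
\begin{proof}
By $G$-equivariance, $\ev_\infty$ makes the pair $(\ol{\CM}_d,D)$ a fiber bundle over $X$. So $\Omega^1(\log D)$ is an extension of the relative logarithmic cotangent bundle by $\ev_\infty^{\ast}\Omega^1_X$. Consider the nondegenerate pairing $(a,c):=\chi_T(X,\lambda_{-t}(\Omega^1_X)\,ac)$. Then $C(a,b,c)=(m(a,b),c)$, where
\begin{equation}\label{eq:m}
m(a,b):=\sum_dQ^d\,(\ev_\infty)_{\ast}\Bigl(\lambda_{-t}\bigl(\Omega^1_{\ol{\CM}_d/X}(\log D)\bigr)\ev_0^{\ast}a\cdot\ev_1^{\ast}b\Bigr).
\end{equation}
Since $m(a,b)\equiv ab$, the operator $m(\,\cdot\,,1)$ is invertible, and $a\star b$ is the solution of $m(a\star b,1)=m(a,b)$. The argument for $\SM_\lambda$ is the same.
\end{proof}

We call $\SA_\lambda:=\SM_\lambda\circ\tau_\lambda$ the \emph{shift operators}, where $\tau_\lambda Q^d=q^{\pair{\lambda}{d}}Q^d$. They form the quantum difference equation of the theory. Set $\ol{\SM}_\lambda:=\SM_\lambda|_{q=1}$ and $\CP_\lambda:=\ol{\SM}_\lambda(1)$.

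\begin{thm}\label{thm:ring}
The product $\star$ is commutative and associative with unit $1$. The resulting ring $QK_T^t(X)$ specializes to $QK_T(X)$ at $t=0$. For $\lambda,\mu\in P^J$, we have $\ol{\SM}_\lambda a=\CP_\lambda\star a$ and $\CP_\lambda\star\CP_\mu=\CP_{\lambda+\mu}$.
\end{thm}

\subsection{The $q$KZ equation and the presentation}
Let $X=G/B$. The algebra $\CH'$ acts $R(T)$-linearly on $K_T(X)\otimes\BK$ by the formulas of Lusztig \cite{Lu2}:
\begin{equation}\label{eq:Lusztig}
\SY_\lambda a=\CL_\lambda a,\qquad
T_i'\CL_\lambda=t^{-1/2}\CL_{s_i\lambda}+(t^{-1/2}-t^{1/2})\frac{\CL_\lambda-\CL_{s_i\lambda}}{1-\CL_{\alpha_i}}\quad(i\in I).
\end{equation}
We extend this action linearly in $Q$. For $i\in I_{\af}$, define the operator
\[
\SR_i(x):=(T_i')^{-1}+(t^{1/2}-t^{-1/2})\frac{x}{1-x}.
\]

\begin{thm}\label{thm:qKZ}
Let $\lambda$ be dominant. Let $\tau_\lambda=s'_{i_1}\cdots s'_{i_l}\pi$ be a reduced expression, with roots $\beta_1,\dots,\beta_l$ as in Section~\ref{sec:DAHA}. Then
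\[
\SM_\lambda=\SR_{i_1}(\tQ^{\beta_1})\cdots\SR_{i_l}(\tQ^{\beta_l})\,\pi.
\]
\end{thm}

These are the operators of the affine $q$KZ equation \cite{Ch}. At $q=1$, the theorem is a Chevalley formula for $\CP_\lambda$.

Let $\sfp^\mu$ ($\mu\in P$) be the Laurent monomials in the variables $\sfp_i=\sfp^{\varpi_i}$. Set
\[
\sy_\lambda:=\sum_\mu(b_{\lambda,\mu}/\gamma_\mu)|_{q=1}\,\sfp^\mu,\qquad H_i:=\sum_\lambda m_{i,\lambda}\,\sy_\lambda.
\]
Thus $H_i$ is the symbol of the Macdonald operator attached to $\chi_i$, with $\sfp^\mu$ standing for $\gamma_\mu\tau_\mu$.

\begin{thm}\label{thm:presentation}
The coefficients of $\sy_\lambda$ lie in $\BZ[t]\bra{Q}$. There is an isomorphism of $R(T)[t]\bra{Q}$-algebras
\[
\bigl(R(T)[t]\bra{Q}\bigr)[\sfp_i^{\pm1}\mid i\in I]\big/(H_i-\chi_i\mid i\in I)\xrightarrow{\ \sim\ }QK_T^t(G/B)
\]
such that $\sfp^\mu\mapsto\CP_\mu$ and $\sy_\lambda\mapsto\CL_\lambda$ for all $\lambda,\mu\in P$.
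\end{thm}

\begin{rem}
If $\varpi_i$ is minuscule, then Macdonald's formula for his operator gives
\[
H_i=\sum_{\mu\in W\varpi_i}\sfp^\mu\prod_{\substack{\alpha\in\Delta^+\\ \pair{\mu}{\alpha^\vee}=-1}}\frac{(1-t^{-1}\tQ^{\alpha^\vee})(1-t\tQ^{\alpha^\vee})}{(1-\tQ^{\alpha^\vee})^2}.
\]
At $t=0$, the factor of $\alpha$ becomes $1-Q_j$ if $\alpha=\alpha_j$, and $1$ if $\alpha$ is not simple. This is the expression in \cite[Theorem~1.1]{BHIKY}. For $X=\BP^1$, the theorem gives
\[
\CO(1)\star\CO(1)=\frac{(1-tQ)\,\chi_1\,\CO(1)-(1-Q)}{1-t^2Q}.
\]
The term linear in $Q$ can be checked directly from \eqref{eq:log}, because $\CM_1$ is the complement of the diagonals in $X^3$.
\end{rem}

For the projection $\pr\colon G/B\to G/P_J$, set
\[
\pr_!(a):=\pr_{\ast}\bigl(\lambda_{-t}(\Omega^1_{\pr})\,a\bigr)\Big/\sum_{w\in W_J}t^{\ell(w)}.
\]
We have $\pr_!\pr^{\ast}=\mathrm{id}$, so the next theorem determines the product of $QK_T^t(G/P_J)$.

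\begin{thm}\label{thm:parabolic}
Let $a,b\in K_T(G/B)$. The coefficients of $a\star b$ are rational functions of $Q$ over $\BF_1$, regular at $Q=(1,\dots,1)$. For every $J\subset I$,
\[
\pr_!(a)\star\pr_!(b)=\pr_!(a\star b)\big|_{Q_j=1\ (j\in J)}.
\]
\end{thm}

\subsection{The Springer resolution}
Let $X=G/B$. Apply the Chern character with $t=e^{-\hbar}$, and filter by cohomological degree, with $\deg Q_i=0$. We show in Section~\ref{sec:Springer} that $\star$ respects this filtration. Let $\ast$ be the associated graded product on $H_T^{\ast}(X;\BQ)[\hbar]\bra{Q}$.

For a Schubert cell $Z$, let $s(Z):=c_{\mathrm{SM}}(Z)/c(TX)\in H^{\ast}(X)$ be its Segre--Schwartz--MacPherson class, and set $s^w:=(-1)^{\ell(w)}s(B^-w)$. By \cite{AMSS2}, the $s^w$ are, up to sign, the stable envelopes of Maulik and Okounkov \cite{MO} for $T^{\ast}X$, specialized at $\hbar=1$ and at zero parameters of $T$. We call $\{s^w\}$ the \emph{stable basis}.

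\begin{thm}\label{thm:Springer}
\textup{(1)} The product $\ast$ is the quantum product of $QH^{\ast}_{T\times\BC^{\ast}}(T^{\ast}X)$, where $\hbar$ is the weight of $\BC^{\ast}$ on the cotangent fibers.

\textup{(2)} After the specialization above, write $s^u\ast s^v=\sum_{w,d}N_{u,v}^{w,d}Q^ds^w$. For general $g_0,g_1,g_\infty\in G$, set
\[
\CU:=\{f\in\CM_d\mid f(0)\in g_0B^-u,\ f(1)\in g_1B^-v,\ f(\infty)\in g_\infty Bw\}.
\]
Then $N_{u,v}^{w,d}=(-1)^{\ell(u)+\ell(v)+\ell(w)}\chi_{\mathrm{top}}(\CU)$.

\textup{(3)} We have $N_{u,v}^{w,d}\ge0$ for all $u,v,w,d$.
\end{thm}

\section{Localization on the space of quasimaps}\label{sec:shift}

In this section and the next, $J$ is arbitrary.

\subsection{Factorization}
Let $Z_d^-(w)\subset\CQ_d$ be the set of tuples in which the coefficient of $z^{d_j}$ in $u_j$ is $wv_j$ for all $j$. Let $Z_d^+(w)\subset\CQ_d$ be the set of tuples in which the constant terms are the $wv_j$. These are the \emph{zastava spaces}. Each is affine and has a unique $\tT$-fixed point. Set $\oZ_d^\pm(w):=Z_d^\pm(w)\cap\CM_d$.

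The next statement is a form of the factorization property of \cite{FM}. We need to keep track of the evaluation maps, so we prove it in Appendix~\ref{sec:appendix}.

\begin{prop}\label{prop:fact}
Let $d=k+m$ with $k,m\ge0$. There are an invariant open neighborhood $N$ of the fixed point $o$ of $U_w\times Z_k^-(w)\times Z_m^+(w)$ and an equivariant \'etale map $\phi\colon N\to\CQ_d$ with $\phi(o)=z^kw$ that have the following properties.

\textup{(1)} $\phi^{-1}(\CM_d)=N\cap(U_w\times\oZ_k^-(w)\times\oZ_m^+(w))$.

\textup{(2)} There are invariant open subsets $N_0\supset N\times\{0\}$ and $N_\infty\supset N\times\{\infty\}$ of $N\times\BP^1$, and equivariant morphisms $n_0\colon N_0\to U_w$ and $n_\infty\colon N_\infty\to U_w$, equal to $1$ over $o$. Whenever $f=\phi(g,f^-,f^+)\in\CM_d$, we have $f=n_0f^-$ on $N_0$ and $f=n_\infty f^+$ on $N_\infty$.
\end{prop}

Set $\hK:=K_T(X)\otimes_{R(T)}\BF\pra{Q}$. Define an $\BF\pra{Q}$-linear operator $\Psi$ on $\hK$ by
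\[
\Psi(a)|_w:=\sum_{d\ge0}t^{|d|}Q^d\loc\bigl(\oZ_d^-(w);\ev_0^{\ast}a\bigr)\qquad(a\in K_T(X),\ w\in X^T).
\]
It is the identity modulo $Q$, and so it is invertible.

\begin{lem}\label{lem:Psi}
We have $\Psi\circ\SA_\lambda=\CL_\lambda\,\tau_\lambda\circ\Psi$. In particular, $\SA_\lambda\SA_\mu=\SA_{\lambda+\mu}$.
\end{lem}
\begin{proof}
We compute $\SG_\lambda(a,c)$ by \eqref{eq:log} and localization on $\CQ_d$. At $z^kw$, we pull back to $N$ by (L1). By (L3), applied to $(n_0(0),n_\infty(\infty))$, we may replace $(f(0),f(\infty))$ by $(f^-(0),f^+(\infty))$. The contribution is then a product by (L2). Summing over $k$ and $m$, we get
\begin{equation}\label{eq:two}
\SG_\lambda(a,c)=\sum_{w\in X^T}\bigl(\CL_\lambda\,\tau_\lambda\Psi(a)\bigr)\big|_w\,\Theta_w(c)\qquad(a\in K_T(X)),
\end{equation}
where
\[
\Theta_w(c):=t^{\dim X}\loc(U_w)\sum_mt^{|m|}Q^m\loc\bigl(\oZ_m^+(w);\ev_\infty^{\ast}c\bigr).
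\]
Modulo $Q$, the series $\Theta_w(c)$ is a nonzero constant times $c|_w$. Hence the $\Theta_w$ are linearly independent, and $\SG_0(\SM_\lambda a,c)=\SG_\lambda(a,c)$ gives $\Psi(\SM_\lambda a)=\CL_\lambda\tau_\lambda\Psi(a)$. Both sides of the asserted identity are $\tau_\lambda$-semilinear, so this proves it.
\end{proof}

\begin{lem}\label{lem:three}
We have $C(\ol{\SM}_\lambda a,b,c)=C_\lambda(a,b,c)$, and this form is symmetric in $a,b,c$.
\end{lem}
\begin{proof}
The symmetry holds because $SL_2$ acts on $\CQ_d$ and on $\CL_\lambda$, commutes with $T$, and realizes all permutations of $0,1,\infty$.

For the identity, we let the middle point move. Put $\BA:=\BP^1\setminus\{0\}$, and consider the $\tT$-equivariant map
\[
\CM_d\times\BC^{\ast}\to(\CQ_d\times\BA)\times X^3,\qquad(f,\zeta)\mapsto\bigl(f,\zeta,f(0),f(\zeta),f(\infty)\bigr).
\]
Multiply its class $\lc$ by $t^{\dim\CM_d}Q^d\,\CL_\lambda\boxtimes a\boxtimes b\boxtimes c$, push forward to $K(\BA)=R(\tT)$, and sum over $d$. Call the result $\widetilde{C}_\lambda(a,b,c)$. Its coefficients are Laurent polynomials in $q$.

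We localize at the points $(z^kw,\infty)$ as in Lemma~\ref{lem:Psi}, now using $N_\infty\subset N\times\BA$ and the automorphism $(n_0(0),n_\infty(\zeta),n_\infty(\infty))$. This gives \eqref{eq:two} for $\widetilde{C}_\lambda$, with $\Theta_w(c)$ replaced by a series that depends only on $w,b,c$. Hence $\widetilde{C}_\lambda(a,b,c)=\widetilde{C}_0(\SM_\lambda a,b,c)$ by Lemma~\ref{lem:Psi}.

To set $q=1$, restrict the group to $T$. We may then restrict from $\BA$ to $\BC^{\ast}$, since both have $K$-group $R(T)$. The substitution $u(z)\mapsto u(\zeta z)$ preserves $\CL_\lambda$ and makes the family constant over $\BC^{\ast}$. Thus $\widetilde{C}_\lambda|_{q=1}=t^{-1}(1-t)\,C_\lambda$, and the identity follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ring}}
The product is commutative with unit $1$ because $C$ is symmetric. By Lemma~\ref{lem:three},
\[
C(\ol{\SM}_\lambda(a\star b),1,c)=C(a\star b,1,\ol{\SM}_\lambda c)=C(a,b,\ol{\SM}_\lambda c)=C(\ol{\SM}_\lambda a,b,c).
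\]
Hence $\ol{\SM}_\lambda(a\star b)=(\ol{\SM}_\lambda a)\star b$. Taking $a=1$ gives $\ol{\SM}_\lambda b=\CP_\lambda\star b$, and therefore
\[
\CP_\lambda\star(a\star b)=(\CP_\lambda\star a)\star b.
\]
Lemma~\ref{lem:Psi} at $q=1$ gives $\CP_\lambda\star\CP_\mu=\CP_{\lambda+\mu}$. An ample line bundle has distinct weights at the points of $X^T$, so its powers span $K_T(X)\otimes\BF_1$. Since $\CP_\lambda\equiv\CL_\lambda$, the $\CP_\lambda$ span $K_T(X)\otimes\BF_1\bra{Q}$. This proves associativity.

The moduli space of stable maps $\ol{M}_{0,3}(X,d)$ contains $\CM_d$ as a dense open subset and has quotient singularities (\cite{FP,KP}). These are rational. If we choose $\ol{\CM}_d$ to dominate it, we see that $C|_{t=0}$ is the generating function of the three-point $K$-theoretic Gromov--Witten invariants. So $\star$ becomes the product of $QK_T(X)$. \qed

\section{The action of the double affine Hecke algebra}\label{sec:Hecke}

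\subsection{Semi-infinite Richardson varieties}
Let $\CM\subset\BP$ be the set of tuples such that $u_j(z)\ne0$ and $([u_j(z)])_j\in X$ for all $z\in\BC^{\ast}$. It is stable under $G(\BC[z^{\pm1}])$ and $\tT$. It is the disjoint union of the sets $z^\xi\CM_d$, where $z^\xi$ multiplies $u_j$ by $z^{\xi_j}$. Its set of fixed points is $\BX:=\{z^\xi w\mid\xi\in H_2(X),\ w\in X^T\}$. The group $W_{\af}$ acts on $\BX$, with $\st_\eta(z^\xi w)=z^{\xi-w^{-1}\eta}w$.

For $x=z^\xi v$ and $x'=z^{\xi+d}w$, set
\[
R(x,x'):=z^\xi\{f\in\CM_d\mid f(0)\in Bv,\ f(\infty)\in B^-w\},\qquad \varphi_x(x'):=\loc_{x'}R(x,x').
\]
The sets $R(x,x')$ partition $\CM$. By (L1), we may compute $\varphi_x(x')$ in any invariant subvariety of $\BP$ that contains $R(x,x')$ and $x'$.

The classes $S_v:=\lc(Bv\to X)/\lc(X\to X)$ form a basis of $K_T(X)\otimes\BF$, and their sum is $1$. Set $[z^\xi v]:=t^{|\xi|}Q^\xi S_v\in\hK$. Let $\mathcal{F}$ be the space of functions $\BX\to\BF$ on whose support $\xi$ is bounded below. Define a bijection $\widehat{\Psi}\colon\hK\to\mathcal{F}$ by
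\[
\loc(U_w\cap B^-)\cdot\Psi(a)|_w=\sum_\xi t^{|\xi|}Q^\xi\,\widehat{\Psi}(a)(z^\xi w).
\]

\begin{lem}\label{lem:basis}
We have $\widehat{\Psi}[x]=\varphi_x$ for all $x\in\BX$.
\end{lem}
\begin{proof}
The automorphism $z^\xi$ of $\BP$ is equivariant, so we may assume $x=v\in X^T$. In a $(G\times\BC^{\ast})$-equivariant good compactification of $\CM_d$, every intersection of boundary components is smooth over $X$ via $\ev_0$. Applying \eqref{eq:VRR} to each of them gives
\[
\loc_{z^dw}(\CM_d;\ev_0^{\ast}S_v)=\loc_{z^dw}\{f\in\CM_d\mid f(0)\in Bv\}.
\]
The action of $U_w$ identifies a neighborhood of $z^dw$ in $\CQ_d$ with $U_w\times Z_d^-(w)$. By (L2) and (L3), the left-hand side is $\loc(U_w)\loc(\oZ_d^-(w);\ev_0^{\ast}S_v)$. We have $U_w=(U_w\cap B)(U_w\cap B^-)$, and the first factor preserves $Bv$. So in this neighborhood the set on the right-hand side is $(U_w\cap B)\times R(v,z^dw)$. Dividing by $\loc(U_w\cap B)$ proves the lemma.
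\end{proof}

\subsection{The action}
For a real affine root $\beta=\alpha+r\delta$ and $x=z^\xi w$, let $\sgn_\beta(x)\in\{1,0,-1\}$ be the sign of $\sum_{j\notin J}\pair{w\varpi_j}{\alpha^\vee}$. Then $\sgn_{y\beta}(yx)=\sgn_\beta(x)$ for $y\in W_{\af}$. Set $g_\beta(x):=\kappa(\beta)$ if $\sgn_\beta(x)=-1$, and $g_\beta(x):=1$ otherwise. The group $W_{\af}$ acts on $\mathcal{F}$ by $(y\varphi)(x)=y(\varphi(y^{-1}x))$. We modify this action by setting
\[
\bs_i:=g_{\alpha_i}^{-1}\circ s_i\circ g_{\alpha_i}\qquad(i\in I_{\af}).
\]

\begin{lem}\label{lem:action}
The $\bs_i$ define an action of $W_{\af}$ on $\mathcal{F}$. The corresponding action on $\hK$ is semilinear over $\BF\pra{Q}$, where $W_{\af}$ fixes the $Q_j$, and it commutes with every $\SA_\lambda$.
\end{lem}
\begin{proof}
Each $\bs_i$ is an involution. Suppose that $s_i$ and $s_k$ generate a finite group, and let $g$ be the product of the $g_\beta$ over the positive roots of this subsystem. Since $s_i$ permutes those roots other than $\alpha_i$, multiplication by $g/g_{\alpha_i}$ commutes with $s_i$. Thus $\bs_i=g^{-1}s_ig$, and likewise $\bs_k=g^{-1}s_kg$. This gives the braid relation.

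Semilinearity holds because $z^\xi$ commutes with $W_{\af}$ and preserves the $g_\beta$. By Lemma~\ref{lem:Psi}, the operator $\SA_\lambda$ corresponds to multiplication by the function $x\mapsto\CL_\lambda|_x$, which is $W_{\af}$-equivariant.
\end{proof}

In this way $\hK$ becomes a module over $\BF\rtimes W_{\af}$, and hence over $\BH$. The main geometric step is to compute this module.

\begin{prop}\label{prop:periodic}
For $i\in I_{\af}$ and $x\in\BX$, we have
\[
T_i[x]=\begin{cases}
t^{1/2}[s_ix]&\text{if }\sgn_{\alpha_i}(x)=1,\\
t^{-1/2}[x]&\text{if }\sgn_{\alpha_i}(x)=0,\\
t^{-1/2}[s_ix]+(t^{-1/2}-t^{1/2})[x]&\text{if }\sgn_{\alpha_i}(x)=-1.
\end{cases}
\]
\end{prop}
\begin{proof}
The third case follows from the first and the quadratic relation.

Let $U_\pm\subset G(\BC[z^{\pm1}])$ be the root subgroups of $\pm\alpha_i$. Let $L$ be the group generated by $\tT$ and $U_\pm$, and let $B_L:=\tT U_+$. If $\sgn_{\alpha_i}(x)=0$, then $L$ fixes $x$. If $\sgn_{\alpha_i}(x)=\pm1$, then $U_\pm$ fixes $x$, and $Lx\simeq\BP^1$ contains $U_\mp x$ as an open subset.

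Grade $V_j[z^{\pm1}]$ by the linear function on weights that is $0$ on $\alpha_i$ and $1$ on the other simple affine roots. The graded pieces are finite-dimensional $L$-modules. For $u\in\BP$, let $\lo(u)$ and $\hi(u)$ be the tuples of lowest and highest homogeneous components. These maps commute with $L$. We claim that
\begin{equation}\label{eq:R}
R(x,x')=\{u\in\CM\mid\lo(u)\in U_+x,\ \hi(u)\in U_-x'\}.
\end{equation}
Let $u\in R(x,x')$. Lift the corresponding map near $z=0$ to $G$, and absorb the scalar power series that multiply the $u_j$ into $T(\BC\bra{z})$. This gives $u=hx$ with $h\in G(\BC\bra{z})$ and $h(0)$ in the unipotent radical of $B$. Such an $h$ is a product $h_1h_2$, where $h_1\in U_+$ and $h_2-1$ strictly raises degrees. Hence $\lo(u)=h_1x$. The same argument at $z=\infty$ gives $\hi(u)\in U_-x'$. This proves one inclusion in \eqref{eq:R}. The other follows because the left-hand sides cover $\CM$ and the right-hand sides are disjoint.

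Fix $x$ and $x'$. Let $Y\subset\BP$ be the set of $u$ with $\hi(u)\in Lx'$ and with all degrees at least $-r$, for a large $r$. This is an $L$-equivariant vector bundle over $Lx'$, with fixed points $x'$ and $s_ix'$. By \eqref{eq:R}, the constructible set
\[
Z_x:=R(x,x')\cup R(x,s_ix')=\{u\in\CM\cap Y\mid\lo(u)\in U_+x\}
\]
is stable under $B_L$. For $p\in\{x',s_ix'\}$, we have
\begin{equation}\label{eq:slice}
\loc_pZ_x=g_{\alpha_i}(p)\,\varphi_x(p).
\end{equation}
Indeed, if $\sgn_{\alpha_i}(p)\ge0$, then $U_-p$ is open in $Lp$, and the part of $Z_x$ over it is $R(x,p)$. If $\sgn_{\alpha_i}(p)=-1$, then $U_+p$ is open in $Lp$, and the part of $Z_x$ over it is $U_+\times R(x,p)$.

Now consider the proper map $L\times^{B_L}Y\to Y$. The fixed points over $p$ are $[1,p]$ and $[s_i,s_ip]$. They lie in the chart $U_-\times Y$ and in its translate by $s_i$, respectively. By (L2) and \eqref{eq:slice},
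\begin{align*}
\loc_p(L\times^{B_L}Z_x)&=\kappa(-\alpha_i)\loc_pZ_x+\kappa(\alpha_i)\,s_i(\loc_{s_ip}Z_x)\\
&=g_{\alpha_i}(p)\,\bigl((1+t^{-1/2}T_i)\varphi_x\bigr)(p).
\end{align*}
If $\sgn_{\alpha_i}(x)=1$, then $L\times^{B_L}Z_x$ maps bijectively onto $Z_x\sqcup Z_{s_ix}$, because $Z_x$ is a fiber of the equivariant map $\lo$ to $Lx=L/B_L$. So $(1+t^{-1/2}T_i)\varphi_x=\varphi_x+\varphi_{s_ix}$. If $\sgn_{\alpha_i}(x)=0$, then $Z_x$ is $L$-stable and $L\times^{B_L}Z_x\simeq\BP^1\times Z_x$ over $Y$. So $(1+t^{-1/2}T_i)\varphi_x=(1+t^{-1})\varphi_x$. Lemma~\ref{lem:basis} completes the proof.
\end{proof}

\begin{cor}\label{cor:module}
\textup{(1)} For $w\in W$, we have $T_wS_e=t^{\ell(w)/2-\ell(w_J)}S_w$, where $w=w^Jw_J$ with $w_J\in W_J$ and $w^J$ minimal.

\textup{(2)} For $\xi\in Q^\vee$, we have $Y^\xi S_e=\tQ^{-\xi}S_e$.

\textup{(3)} The finite Weyl group preserves $K_T(X)\otimes\BF$, fixes $1$, and commutes with multiplication by $\CL_\lambda$.
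\end{cor}
\begin{proof}
Apply Proposition~\ref{prop:periodic} along a reduced word for $y\in W_{\af}$, starting from $[e]$. The signs that occur are the $\sgn_\beta(e)$, where $\beta$ runs through the inversions of $y$. If $y=w$, or if $y=\st_\xi$ with $\xi$ dominant, each inversion has positive finite part, so no sign is $-1$. The number of zero signs is $\ell(w_J)$ in the first case and $\pair{2\rho_J}{\xi}$ in the second. This gives (1), and also
\[
Y^\xi S_e=t^{\pair{\rho-2\rho_J}{\xi}}[z^{-\xi}e]=\tQ^{-\xi}S_e,
\]
which implies (2).

The first two assertions of (3) follow from the proposition and $1=\sum S_v$. An element $a\in K_T(X)\otimes\BF$ is determined by the restriction of $\widehat{\Psi}(a)$ to the $W$-stable subset $X^T\subset\BX$. On these restrictions, $\CL_\lambda$ acts by the equivariant function $w\mapsto\e^{w\lambda}$. This gives the last assertion.
\end{proof}

\section{The proof of the Ruijsenaars-type presentation}\label{sec:proof}

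\subsection{Two lemmas}
Let $X=G/B$. Then $W_{\af}$ acts simply transitively on $\BX$.

\begin{lem}\label{lem:Schur}
An $\BF\pra{Q}$-linear operator on $\hK$ that commutes with $W_{\af}$ is multiplication by an element of $\BK\pra{Q}$.
\end{lem}
\begin{proof}
Transport the operator to $\mathcal{F}$, and let $E(x',x)$ be its matrix in the delta functions. By linearity, $E(z^{\xi'}w',z^\xi w)$ depends only on $w$, $w'$, and $\xi'-\xi$. Moreover, $\xi'-\xi$ is bounded below on the support of $E$.

Commutation with $\bs_i$ says that $E(s_ix',s_ix)$ is a nonzero multiple of $s_iE(x',x)$. The multiple is $1$ if $w=w'$, since $g_{\alpha_i}(z^\xi w)$ depends only on $w$. In particular, the support of $E$ is stable under $W_{\af}$. The translation $\st_\eta$ changes $\xi'-\xi$ by $(w^{-1}-w'^{-1})\eta$, which is not bounded below unless $w=w'$. So $E$ is supported on $w=w'$, and there $E(yx',yx)=yE(x',x)$ for all $y\in W_{\af}$. Taking translations for $y$ shows that the entries are translation invariant, so they lie in $\BK$. Taking $y\in W$ shows that they do not depend on $w$.
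\end{proof}

For $f\in\BF$, let $\lim f$ be the limit as $s\to\infty$ after the substitution $\e^\mu\mapsto s^{\pair{\mu}{2\rho^\vee}}\e^\mu$, with $q$ fixed. We apply $\lim$ to series in $Q$ coefficientwise. Limits of motivic Chern classes of this kind appear in \cite{Kon}.

\begin{lem}\label{lem:limit}
For dominant $\lambda$, we have $\lim\e^{-\lambda}\Psi(\CL_\lambda)|_e=1$.
\end{lem}
\begin{proof}
The constant term is $1$. Let $d\ne0$, and let $(\ol{Z},D)$ be a good compactification of $\oZ_d^-(e)$ over $Z_d^-(e)\times X$. The coefficient of $Q^d$ is a sum, over the components $F$ of $\ol{Z}^{\tT}$, of
\[
\chi\Bigl(F,\ \e^{-\lambda}\ev_0^{\ast}\CL_\lambda\cdot\lambda_{-t}(\Omega^1_{\ol{Z}}(\log D))\big/\lambda_{-1}(N_F^\vee)\Bigr).
\]
Expand this by the Riemann--Roch theorem in Chern roots. The first factor has weight $w\lambda-\lambda$ for some $w$, so it has a finite limit. A conormal direction of weight $\beta$ contributes $(1-t\e^\beta x)/(1-\e^\beta x)$ with $x-1$ nilpotent, unless it is conormal to a component of $D$. In that case it contributes $(1-t)/(1-\e^\beta x)$. All these factors have finite limits, and the last one tends to $0$ if $\pair{\beta}{\rho^\vee}>0$. The remaining factors do not involve $s$. So it suffices to find a component of $D$ containing $F$ whose local equation has positive $\rho^\vee$-weight.

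At a point of $F$, choose local coordinates that are weight vectors and include equations for the components of $D$. Let $\Sigma$ be the smooth germ on which the coordinates of positive $\rho^\vee$-weight vanish. Every function of positive weight vanishes on $\Sigma$. On $Z_d^-(e)$, this applies to all coefficients of $u_j$ along weight vectors other than $v_j$. Hence $u_j\in\BC[z]v_j$ on $\Sigma$. Since $d\ne0$, some $u_j$ has a zero, and so $\Sigma\subset D$. Thus one of the coordinates defining $\Sigma$ is the equation of a component of $D$. This component contains $F$, because the coordinate has nonzero weight.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:qKZ}}
Define $\iota\colon\CD=\CR\otimes\CH'\to\hK$ by $\iota(g\,\omega(h)):=g\cdot hS_e$ for $g\in\CR$ and $h\in\CH$. By Corollary~\ref{cor:module}\,(1), it is a bijection onto $\bigoplus_w\CR[P]\,S_w$. By Corollary~\ref{cor:module}\,(2) and \eqref{eq:duality}, the defining formula holds for all $h\in\BH$. Hence
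\[
\iota(\mathsf{D}\,\omega(h))=h\,\iota(\mathsf{D})\qquad(\mathsf{D}\in\CD,\ h\in\BH).
\]
So left multiplications on $\CD$ correspond to operators that commute with $\BH$.

Let $\mathbf{1}_+:=\sum_{w\in W}t^{-\ell(w)/2}T_w$. Then $\mathbf{1}_+S_e=\sum_wS_w=1$ and $\mathbf{1}_+T_i=t^{-1/2}\mathbf{1}_+$ for $i\in I$. The latter identity implies that $w\,\omega(\mathbf{1}_+)=\omega(\mathbf{1}_+)$ for $w\in W\subset\CD$. The class $S_e$ is supported at $e$, so Corollary~\ref{cor:module}\,(3) gives $h\e^\lambda S_e=\CL_\lambda\cdot hS_e$ for $h\in\CH$. We also have
\[
\e^\lambda T_i=T_i\e^{s_i\lambda}+(t^{-1/2}-t^{1/2})\frac{\e^\lambda-\e^{s_i\lambda}}{1-\e^{\alpha_i}}.
\]
These identities show that left multiplication of $\CH'$ on itself corresponds under $\iota$ to the action \eqref{eq:Lusztig}.

Let $\SB_\lambda$ correspond to left multiplication by $\gamma_\lambda\tau_\lambda$. It is $\BK[P]$-linear and $\tau_\lambda$-semilinear over $\CR$, so it extends to a $\tau_\lambda$-semilinear operator on $\hK$. We have $\SB_\lambda\SB_\mu=\SB_{\lambda+\mu}$. The extension commutes with each $\bs_i$, because it does so on the basis $S_w$. By Lemmas~\ref{lem:action} and \ref{lem:Schur}, there are $\epsilon_\lambda\in\BK\pra{Q}$ with $\SB_\lambda=\epsilon_\lambda\SA_\lambda$.

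Applying $\iota$ to $\SY_\lambda\,\omega(\mathbf{1}_+)=\sum_\mu b_{\lambda,\mu}\tau_\mu\,\omega(\mathbf{1}_+)$, we obtain
\begin{equation}\label{eq:expansion}
\CL_\lambda=\sum_\mu\frac{b_{\lambda,\mu}}{\gamma_\mu}\,\epsilon_\mu\,\SA_\mu(1)\qquad(\lambda\in P).
\end{equation}
Let $\lambda$ be dominant. By Lemma~\ref{lem:Psi},
\[
\e^{-\lambda}\Psi(\CL_\lambda)|_e=\sum_{\mu\le\lambda}\frac{b_{\lambda,\mu}}{\gamma_\mu}\,\epsilon_\mu\,\e^{\mu-\lambda}\,\tau_\mu\bigl(\Psi(1)|_e\bigr).
\]
Take the limit, using Lemma~\ref{lem:limit} for $\lambda$ and for $0$. By \eqref{eq:leading}, the result is $\epsilon_\lambda=1$. Dominant weights generate $P$, so $\SA_\lambda=\SB_\lambda$ and $\epsilon_\lambda=1$ for all $\lambda$.

Finally, we have $\bc(\tQ^{a_i})s_i'=\SR_i(\tQ^{a_i})$ in $\CD$. Let $h'\in\CH'$. In $\tau_\lambda h'=s'_{i_1}\cdots s'_{i_l}\pi h'$, substitute this identity from right to left, moving the coefficients to the left at each step. By \eqref{eq:leading}, we get
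\[
\gamma_\lambda\tau_\lambda h'=\SR_{i_1}(\tQ^{\beta_1})\cdots\SR_{i_l}(\tQ^{\beta_l})\,\pi h',
\]
where on the right all functions of $Q$ are written to the left of the elements of $\CH'$. Applying $\iota$ gives the formula for $\SM_\lambda$. \qed

\subsection{Proof of Theorem~\ref{thm:presentation}}
Formula \eqref{eq:expansion} now reads $\CL_\lambda=\sum_\mu(b_{\lambda,\mu}/\gamma_\mu)\SM_\mu(1)$. The $\CL_\nu$ form a $\BZ$-basis of $K_G(X)$ and are linearly independent over $\BK$. By Lemma~\ref{lem:def}, the class $\SM_\mu(1)$ lies in $K_G(X)[t,q^{\pm1}]\bra{Q}$ and is congruent to $\CL_\mu$. By induction on the exponent of $Q$, the series $b_{\lambda,\mu}/\gamma_\mu$ lies in $\BZ[t,q^{\pm1}]\bra{Q}$ and has constant term $\delta_{\lambda,\mu}$.

Put $A:=\BZ[t]\bra{Q}$. By Theorem~\ref{thm:ring}, the assignment $\sfp^\mu\mapsto\CP_\mu$ is a ring homomorphism from $A[\sfp^{\pm1}]$ to $QK_T^t(X)$. Setting $q=1$ above shows that it sends $\sy_\lambda$ to $\CL_\lambda$. As $\lambda$ runs over the weights of an irreducible module, the $\sy_\lambda$ are obtained from the $\sfp^\lambda$ by a finite matrix that is congruent to the identity. Hence the $\sy_\lambda$ form an $A$-basis of $A[\sfp^{\pm1}]$, and the homomorphism is a bijection
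\[
A[\sfp^{\pm1}]\xrightarrow{\ \sim\ }A\otimes_\BZ K_G(X).
\]
The trivial bundle with fiber $V_i$ is filtered by line bundles, so $\sum_\lambda m_{i,\lambda}\CL_\lambda=\chi_i$. Therefore multiplication by $H_i$ corresponds to the action of $\chi_i\in R(G)=\BZ[\chi_i\mid i\in I]$.

Now extend scalars from $A\otimes R(G)$ to $R(T)[t]\bra{Q}$. The left-hand side becomes the quotient ring in the theorem. The right-hand side becomes $K_T(X)[t]\bra{Q}$, because $K_G(X)$ is finite and free over $R(G)$ and $K_T(X)=R(T)\otimes_{R(G)}K_G(X)$. \qed

\subsection{Proof of Theorem~\ref{thm:parabolic}}
Let $X$ be any flag manifold of $G$. By Proposition~\ref{prop:periodic}, the matrices of the $\bs_i$ in the basis $S_w$ are Laurent polynomials in $Q$ and are regular at $q=1$. We specialize to $q=1$ for the rest of the proof. Then $W_{\af}$ acts on $\mathcal{V}_X:=K_T(X)\otimes\BF_1[Q^{\pm1}]$, and the translations act linearly. On $K_T(X)\otimes\BF_1\pra{Q}$, they commute with multiplication by the $\CP_\lambda$, which span this ring. Hence
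\begin{equation}\label{eq:Seidel}
\st_\xi(b)=\st_\xi(1)\star b.
\end{equation}

Extend $\pr_!$ to a map $\mathcal{V}_{G/B}\to\mathcal{V}_{G/P_J}$ by $Q_j\mapsto1$ for $j\in J$. The cell $Bw\subset G/B$ is the product of its image with an affine space of dimension $\ell(w_J)$. So $\pr_!S_w=c\,t^{-\ell(w_J)}S_w$ for a constant $c$. By Corollary~\ref{cor:module}\,(1) and (2), we get $\pr_!(hS_e)=c\,hS_e$ for all $h=\e^\lambda T_wY^\xi$. Thus $\pr_!$ commutes with the $T_i$, and therefore with $W_{\af}$.

Next we show that the $\st_\xi(1)$ span the fiber of $\mathcal{V}_{G/B}$ at $Q=(1,\dots,1)$. In this fiber, the $\BQ(t^{1/2})$-span of the $S_w$ is the principal series module induced from the character $\nu\colon Y^\xi\mapsto t^{-\pair{\rho}{\xi}}$. Its $Y$-weights are the $W$-translates of $\nu$, and they are distinct. The vector $S_e$ has weight $\nu$. So does the linear form $S_w\mapsto t^{-\ell(w)}$, since it is a homomorphism onto the module on which every $T_i$ acts by $t^{-1/2}$. This form does not vanish on $1=\sum S_w$. Hence a polynomial in the $Y^\xi$ sends $1$ to $S_e$, and $1$ generates the fiber under $\BF_1\rtimes W_{\af}$. Since $W$ fixes $1$, the assertion follows.

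By Nakayama's lemma, we can write $a=\sum_\xi g_\xi\,\st_\xi(1)$ with finitely many $g_\xi\in\BF_1(Q)$, all regular at $(1,\dots,1)$. By \eqref{eq:Seidel}, we have $a\star b=\sum_\xi g_\xi\,\st_\xi(b)$, which proves the rationality. Let $\bar g_\xi$ be the specialization of $g_\xi$ at $Q_j=1$ for $j\in J$. Using \eqref{eq:Seidel} on $G/P_J$, we get
\[
\pr_!(a\star b)=\sum_\xi\bar g_\xi\,\st_\xi(\pr_!b)=\Bigl(\sum_\xi\bar g_\xi\,\st_\xi(1)\Bigr)\star\pr_!b=\pr_!a\star\pr_!b.
\]
This proves the theorem. \qed

\section{The proof of the theorem on the Springer resolution}\label{sec:Springer}

Throughout this section, $X=G/B$ and $D_\lambda:=c_1(\CO_X(\lambda))=-c_1(\CL_\lambda)$.

\subsection{Proof of Theorem~\ref{thm:Springer}\,(1)}
The ring $H_T^{\ast}(X;\BQ)[\hbar]$ is generated by the $D_\lambda$ over its coefficient ring. Let $s_i$ act on it by $D_\lambda\mapsto D_{s_i\lambda}$. The operators
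\[
\sigma_i:=s_i+\hbar\,D_{\alpha_i}^{-1}(1-s_i)
\]
generate the Springer action of $W$. We write $\sigma_\alpha$ for the action of $s_\alpha$. The main theorem of \cite{BMO} states that quantum multiplication by $D_\lambda$ on $T^{\ast}X$ is the operator
\begin{equation}\label{eq:BMO}
D_\lambda+\hbar\sum_{\alpha\in\Delta^+}\pair{\lambda}{\alpha^\vee}\frac{Q^{\alpha^\vee}}{1-Q^{\alpha^\vee}}(\sigma_\alpha-1).
\end{equation}

If $\mathcal{E}$ has Chern roots $x_k$ and $t=e^{-\hbar}$, then the lowest term of $\mathrm{ch}\,\lambda_{-t}(\mathcal{E}^\vee)$ is $c^\hbar(\mathcal{E}):=\prod_k(\hbar+x_k)$. By Grothendieck--Riemann--Roch, the operation \eqref{eq:m} extends to the completed cohomology and preserves the filtration. Its graded part is
\begin{equation}\label{eq:mH}
m^H(a,b)=\sum_dQ^d\,(\ev_\infty)_{\ast}\Bigl(c^\hbar\bigl(T_{\ol{\CM}_d/X}(-\log D)\bigr)\ev_0^{\ast}a\cdot\ev_1^{\ast}b\Bigr).
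\end{equation}
Hence $\star$ is filtered, and its graded product satisfies $m^H(a\ast b,1)=m^H(a,b)$.

By \eqref{eq:Lusztig}, the action of $\CH'$ is filtered. The graded part of $T_i'$ is $\sigma_i$, and that of $\SY_\lambda$ is $1$. So the graded part of $T_y'$ is the Springer action of the image of $y$ in $W$.

Let $\lambda$ be dominant, and expand the product in Theorem~\ref{thm:qKZ}. The term without scalar factors is $\SY_\lambda=\CL_\lambda$. The lowest term of $t^{1/2}-t^{-1/2}$ is $-\hbar$. Deleting the $k$-th letter from $\tau_\lambda$ leaves $s_{\beta_k}\tau_\lambda$, whose image in $W$ is $s_\alpha$ if $\beta_k=\alpha^\vee+r\delta$. Therefore $\ol{\SM}_\lambda-1$ raises degrees, and its part of degree one is
\[
-D_\lambda-\hbar\sum_{\alpha\in\Delta^+}\pair{\lambda}{\alpha^\vee}\frac{Q^{\alpha^\vee}}{1-Q^{\alpha^\vee}}\,\sigma_\alpha.
\]
By Theorem~\ref{thm:ring}, this operator is $\ast$-multiplication by its value on $1$. Since $\sigma_\alpha(1)=1$, we conclude that $\ast$-multiplication by $D_\lambda$ is \eqref{eq:BMO}. By Nakayama's lemma, the $D_\lambda$ generate both quantum rings, so the two products agree. \qed

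\subsection{Proof of Theorem~\ref{thm:Springer}\,(2)}
Let $Z_0,Z_1,Z_\infty$ be general translates of smooth locally closed subvarieties of $X$, with good compactifications $\Sigma_j\to X$. We no longer require equivariance. The class $s(Z_j)$ is the pushforward of $c(T_{\Sigma_j}(-\log))/c(TX)$.

By Kleiman's transversality theorem, the fiber product of $\ol{\CM}_d$ and $\prod_j\Sigma_j$ over $X^3$ is a good compactification of $\{f\in\CM_d\mid f(j)\in Z_j\}$. The class of its logarithmic tangent bundle is
\[
T_{\ol{\CM}_d}(-\log D)+\sum_j\bigl(T_{\Sigma_j}(-\log)-\ev_j^{\ast}TX\bigr).
\]
The logarithmic Gauss--Bonnet formula and \eqref{eq:mH} give
\begin{equation}\label{eq:GB}
\int_Xc(TX)\,m^H\bigl(s(Z_0),s(Z_1)\bigr)\,s(Z_\infty)=\sum_dQ^d\,\chi_{\mathrm{top}}\{f\in\CM_d\mid f(j)\in Z_j\}.
\end{equation}

Take $Z_1=X$, so that $s(Z_1)=1$. For $d\ne0$, rotation of $\BP^1$ acts on the variety on the right without fixed points, so its Euler characteristic vanishes. Hence $m^H(a,1)=a$, and $a\ast b=m^H(a,b)$. For $d=0$, the formula gives
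\[
\int_Xc(TX)\,s(B^-v)\,s(Bw)=\chi_{\mathrm{top}}(B^-v\cap Bw)=\delta_{v,w},
\]
where we count $T$-fixed points in the last step. Thus, for translates of $B^-u$, $B^-v$, and $Bw$, the left-hand side of \eqref{eq:GB} is the coefficient of $s(B^-w)$ in $s(B^-u)\ast s(B^-v)$. \qed

\subsection{Proof of Theorem~\ref{thm:Springer}\,(3)}
We may assume that $\CU$ is nonempty. It is smooth of dimension $|d|+\ell(w)-\ell(u)-\ell(v)$, and $|d|$ is even. So we must show that $(-1)^{\dim\CU}\chi_{\mathrm{top}}(\CU)\ge0$.

The complement of $\oZ_d^-(w)$ in the affine variety $Z_d^-(w)$ is the zero set of one function \cite[\S4]{BF}. Hence $\ev_\infty^{-1}(Bw)\simeq Bw\times\oZ_d^-(w)$ is affine. Since Schubert cells are affine, $\CU$ is affine too.

Let $\mathfrak{M}$ be the stack of three-pointed stable maps of genus zero and degree $d$. It is smooth and proper, and the complement of $\CM_d$ is a normal crossing divisor \cite{FP}. Let $\Sigma_j\to X$ be the Bott--Samelson compactifications of the three translated cells. Let $\ol{\CU}$ be the fiber product of $\mathfrak{M}$ and $\prod_j\Sigma_j$ over $X^3$. By Kleiman's theorem, $\ol{\CU}$ is a smooth proper Deligne--Mumford stack, and $\ol{\CU}\setminus\CU$ is a normal crossing divisor. Each of its components lies over exactly one boundary divisor of one of $\mathfrak{M},\Sigma_0,\Sigma_1,\Sigma_\infty$.

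\begin{lem}\label{lem:unit}
There is an invertible function on $\CU$ that has a zero or a pole along every component of $\ol{\CU}\setminus\CU$.
\end{lem}
\begin{proof}
We work with divisor classes over $\BQ$. The three marked points define a map from the universal curve $p\colon\mathfrak{C}\to\mathfrak{M}$ to $\BP^1$. Let $h$ be the pullback of the class of a point, and let $f\colon\mathfrak{C}\to X$ be the universal map.

Over a general point of a boundary divisor $\Gamma\subset\mathfrak{M}$, the curve has two components, and one of them is contracted in $\BP^1$. These contracted components sweep out a divisor $E_\Gamma\subset\mathfrak{C}$. Each carries at most one marked point, so by stability $f$ has nonzero degree $d_\Gamma$ on it. We write $j\in\Gamma$ if it carries the marked point $j$.

Outside a subset of codimension two in $\mathfrak{M}$, the class
\[
f^{\ast}D_\lambda-\pair{\lambda}{d}h+\sum_\Gamma\pair{\lambda}{d_\Gamma}E_\Gamma
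\]
has degree zero on every component of every fiber. So it equals $p^{\ast}\Lambda_\lambda$ for a class $\Lambda_\lambda$ that is linear in $\lambda$. Restricting to the three sections, we get
\begin{equation}\label{eq:rel1}
\Lambda_\lambda=\ev_j^{\ast}D_\lambda+\sum_{\Gamma\ni j}\pair{\lambda}{d_\Gamma}\Gamma\qquad(j=0,1,\infty).
\end{equation}
Since $p_{\ast}(E_\Gamma^2)=-\Gamma$, we also get
\[
p_{\ast}(f^{\ast}D_\lambda^2)=2\pair{\lambda}{d}\Lambda_\lambda-\sum_\Gamma\pair{\lambda}{d_\Gamma}^2\Gamma.
\]
The $W$-invariant class $\sum_{\alpha\in\Delta^+}D_\alpha^2$ vanishes on $X$. Summing over $\lambda=\alpha\in\Delta^+$ therefore gives
\begin{equation}\label{eq:rel2}
\sum_\Gamma\Bigl(\sum_{\alpha\in\Delta^+}\pair{\alpha}{d_\Gamma}^2\Bigr)\Gamma=\Lambda_\mu,\qquad\mu:=2\sum_{\alpha\in\Delta^+}\pair{\alpha}{d}\alpha.
\end{equation}

Say that a boundary component of $\ol{\CU}$ has \emph{type $j$} if it comes from $\Sigma_j$ or from some $\Gamma\ni j$. The extremal Pl\"ucker coordinates trivialize $\CO_X(\lambda)$ on the $j$-th cell. So by \eqref{eq:rel1}, the pullback of $\Lambda_\lambda$ to $\ol{\CU}$ is represented by a divisor $F_j(\lambda)$ supported on the components of type $j$. The extremal section of $\CO_X(\rho)$ vanishes on the whole boundary of a Schubert variety. Hence $F_j(\rho)$ has a positive coefficient on each component of type $j$.

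The divisors $F_0(\rho)-F_1(\rho)$ and $F_0(\rho)-F_\infty(\rho)$ are rationally trivial, and together they involve every component that has a type. The left-hand side of \eqref{eq:rel2} minus $F_0(\mu)$ is also rationally trivial, and it has a positive coefficient on every remaining component. A general rational combination of these three divisors involves all components. A multiple of it is the divisor of the required function.
\end{proof}

Take a local system of rank one on $\BC^{\ast}$ whose monodromy is not a root of unity. Let $\mathcal{E}$ be its pullback to $\CU$ by the function in Lemma~\ref{lem:unit}. Then $\mathcal{E}$ has nontrivial monodromy around every branch of the boundary. So its extension by zero to $\ol{\CU}$ equals its derived direct image, and
\[
H_c^k(\CU,\mathcal{E})\simeq H^k(\CU,\mathcal{E})\qquad\text{for all $k$}.
\]
Since $\CU$ is smooth and affine, the right-hand side vanishes for $k>\dim\CU$, and the left-hand side vanishes for $k<\dim\CU$. The Euler characteristic of $\mathcal{E}$ is $\chi_{\mathrm{top}}(\CU)$. Therefore
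\[
N_{u,v}^{w,d}=(-1)^{\dim\CU}\chi_{\mathrm{top}}(\CU)=\dim H^{\dim\CU}(\CU,\mathcal{E})\ge0.
\]
This completes the proof of Theorem~\ref{thm:Springer}. \qed

\appendix

\section{Proof of Proposition~\ref{prop:fact}}\label{sec:appendix}

After translating by $w$, we may assume $w=e$. We write $U=U_e$ and omit $w$ from the notation.

Let $\mathcal{B}$ be the variety of tuples of polynomials $F_j^-\in\BC[z^{-1}]$ and $F_j^+\in\BC[z]$ with the following properties. Their degrees are at most $k_j$ and $m_j$, their constant terms are $1$, and the products $F^\pm:=\prod_jF_j^\pm$ have no common zero in $\BC^{\ast}$. Addition of disjoint divisors on $\BP^1$ is \'etale. So the map $(F_j^\pm)\mapsto([z^{k_j}F_j^-F_j^+])_j$ from $\mathcal{B}$ to $\prod_j\BP^{d_j}$ is \'etale.

The coefficients of $v_j$ in $u_j$ define a map from an open neighborhood of $z^ke$ in $\CQ_d$ to $\prod_j\BP^{d_j}$. Let $N'$ be the fiber product of this map with $\mathcal{B}$. It is \'etale over $\CQ_d$. We normalize $u_j$ so that its coefficient of $v_j$ is $z^{k_j}F_j^-F_j^+$, which shows that $N'$ is affine. We will identify $N'$ with an open subset of $U\times Z_k^-\times Z_m^+$.

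For an affine variety $S$ over $\mathcal{B}$, cover $S\times\BP^1$ by the affine open subsets
\[
S_0:=\{z\ne\infty,\ F^+\ne0\},\qquad S_\infty:=\{z\ne0,\ F^-\ne0\}.
\]
We have $H^0(S\times\BP^1,\CO)=\CO(S)$ and $H^1(S\times\BP^1,\CO)=0$. By induction along a central series of $U$, every morphism $S_0\cap S_\infty\to U$ is a product, in either order, of a morphism regular on $S_0$ and one regular on $S_\infty$. The factors are unique up to a morphism $S\to U$.

Take $S=N'$. On $S_0\cap S_\infty$, the point $([u_j])$ lies in the open $U$-orbit. So $u_j=z^{k_j}F_j^-F_j^+\,n\,v_j$ for a unique $n\colon S_0\cap S_\infty\to U$. Factor it uniquely as
\[
n=n_0n^-=n_\infty n^+,\qquad n^-(\infty)=n^+(0)=1,
\]
where $n_0$ and $n^+$ are regular on $S_0$, and $n_\infty$ and $n^-$ are regular on $S_\infty$. Set $u_j^-:=z^{k_j}F_j^-n^-v_j$ and $u_j^+:=F_j^+n^+v_j$. Then
\begin{equation}\label{eq:glue}
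u_j=F_j^+\,n_0\,u_j^-=z^{k_j}F_j^-\,n_\infty\,u_j^+.
\end{equation}
By definition, $z^{-k_j}u_j^-$ is regular and nowhere zero on $S_\infty$, with value $v_j$ at $\infty$. By \eqref{eq:glue}, $u_j^-$ is regular on $S_0$. Hence $u^-\in Z_k^-$. In the same way, $u_j^+$ is nowhere zero on $S_0$, and $u^+\in Z_m^+$.

The $F_j^\pm$ are recovered from the coefficients of $v_j$ in $u_j^\pm$. Let $N\subset U\times Z_k^-\times Z_m^+$ be the affine open subset where the resulting $F^\pm$ have no common zero. We have constructed a morphism $(n_0(0),u^-,u^+)\colon N'\to N$.

To invert it, take $S=N$. The tuples $u^\pm$ determine $n^\pm$. There is a unique factorization $n^+(n^-)^{-1}=n_\infty^{-1}n_0$ with the prescribed value of $n_0(0)$. The two expressions in \eqref{eq:glue} then agree, and they define polynomials $u_j$ of degree at most $d_j$. This gives the inverse, so $N\simeq N'$. We take $\phi$ to be the projection to $\CQ_d$, and set $N_0:=S_0$ and $N_\infty:=S_\infty$.

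By uniqueness of the factorizations, all these maps are equivariant, and $n_0=n_\infty=1$ over $o$. By \eqref{eq:glue}, the base points of $u$ on $S_0$ are those of $u^-$, and its base points on $S_\infty$ are those of $u^+$. Moreover, $u^-$ has none on $S_\infty$, and $u^+$ has none on $S_0$. This proves (1). Property (2) is \eqref{eq:glue}. \qed

\begin{thebibliography}{GMSXZZ}

\bibitem[AMSS1]{AMSS1} P.~Aluffi, L.~C.~Mihalcea, J.~Sch\"urmann, and C.~Su, Motivic Chern classes of Schubert cells, Hecke algebras, and applications to Casselman's problem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} (4) \textbf{57} (2024), 87--141.

\bibitem[AMSS2]{AMSS2} P.~Aluffi, L.~C.~Mihalcea, J.~Sch\"urmann, and C.~Su, Shadows of characteristic cycles, Verma modules, and positivity of Chern--Schwartz--MacPherson classes of Schubert cells, \emph{Duke Math. J.} \textbf{172} (2023).

\bibitem[BHIKY]{BHIKY} K.~Brahma, Y.~Huang, T.~Ikeda, T.~Kouno, and K.~Yamaguchi, Minuscule relations in quantum $K$-theory of flag varieties, arXiv:2609.21360.

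\bibitem[BSY]{BSY} J.-P.~Brasselet, J.~Sch\"urmann, and S.~Yokura, Hirzebruch classes and motivic Chern classes for singular spaces, \emph{J. Topol. Anal.} \textbf{2} (2010).

\bibitem[BF]{BF} A.~Braverman and M.~Finkelberg, Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds, \emph{J. Amer. Math. Soc.} \textbf{27} (2014).

\bibitem[BFS]{BFS} A.~Braverman, M.~Finkelberg, and J.~Shiraishi, Macdonald polynomials, Laumon spaces and perverse coherent sheaves, arXiv:1206.3131.

\bibitem[BMO]{BMO} A.~Braverman, D.~Maulik, and A.~Okounkov, Quantum cohomology of the Springer resolution, \emph{Adv. Math.} \textbf{227} (2011).

\bibitem[CCCL]{CCCL} K.~F.~Chan, K.~Chan, C.~H.~Chow, and C.~H.~E.~Lam, Iwahori--Coulomb branches, stable envelopes, and quantum cohomology of cotangent bundles of flag varieties, arXiv:2601.19691.

\bibitem[Ch]{Ch} I.~Cherednik, Quantum Knizhnik--Zamolodchikov equations and affine root systems, \emph{Comm. Math. Phys.} \textbf{150} (1992).

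\bibitem[FM]{FM} M.~Finkelberg and I.~Mirkovi\'c, Semi-infinite flags I. Case of global curve $\BP^1$, \emph{Amer. Math. Soc. Transl. Ser. 2} \textbf{194} (1999).

\bibitem[FP]{FP} W.~Fulton and R.~Pandharipande, Notes on stable maps and quantum cohomology, arXiv:alg-geom/9608011.

\bibitem[Gi]{Gi} A.~Givental, On the WDVV equation in quantum $K$-theory, \emph{Michigan Math. J.} \textbf{48} (2000).

\bibitem[GL]{GL} A.~Givental and Y.-P.~Lee, Quantum $K$-theory on flag manifolds, finite-difference Toda lattices and quantum groups, \emph{Invent. Math.} \textbf{151} (2003).

\bibitem[GMSXZZ]{GMSXZZ} W.~Gu, L.~C.~Mihalcea, E.~Sharpe, W.~Xu, H.~Zhang, and H.~Zou, Quantum $K$ Whitney relations for partial flag varieties, preprint, 2023.

\bibitem[HK1]{HK} I.~Huq-Kuruvilla, Quantum $K$-rings of partial flag varieties, Coulomb branches, and the Bethe ansatz, preprint, 2024.

\bibitem[HK2]{HK2} I.~Huq-Kuruvilla, Multiplicative quantum cobordism theory, preprint, 2021.

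\bibitem[IMT]{IMT} H.~Iritani, T.~Milanov, and V.~Tonita, Reconstruction and convergence in quantum $K$-theory via difference equations, \emph{Int. Math. Res. Not.} (2015).

\bibitem[Ka1]{Ka1} S.~Kato, Loop structure on equivariant $K$-theory of semi-infinite flag manifolds, \emph{Ann. of Math.} (2) \textbf{202} (2025).

\bibitem[Ka2]{Ka2} S.~Kato, On quantum $K$-groups of partial flag manifolds, arXiv:1906.09343.

\bibitem[KP]{KP} B.~Kim and R.~Pandharipande, The connectedness of the moduli space of maps to homogeneous spaces, in \emph{Symplectic Geometry and Mirror Symmetry}, World Scientific, 2001.

\bibitem[Kon]{Kon} J.~Koncki, Motivic Chern classes of configuration spaces, \emph{Fund. Math.} \textbf{254} (2021).

\bibitem[KPSZ]{KPSZ} P.~Koroteev, P.~P.~Pushkar, A.~V.~Smirnov, and A.~M.~Zeitlin, Quantum $K$-theory of quiver varieties and many-body systems, \emph{Selecta Math. (N.S.)} \textbf{27} (2021).

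\bibitem[Ko]{Ko} T.~Kouno, Quantum $K$-theoretic Whitney relations for type $C$ flag manifolds, arXiv preprint, December 2025.

\bibitem[KN]{KN} T.~Kouno and S.~Naito, Borel-type presentation of the torus-equivariant quantum $K$-ring of flag manifolds of type $C$, \emph{Forum Math. Sigma} \textbf{13} (2025), e198.

\bibitem[Lee]{Lee} Y.-P.~Lee, Quantum $K$-theory, I: Foundations, \emph{Duke Math. J.} \textbf{121} (2004).

\bibitem[LP]{LP} Y.-P.~Lee and R.~Pandharipande, A reconstruction theorem in quantum cohomology and quantum $K$-theory, \emph{Amer. J. Math.} \textbf{126} (2004).

\bibitem[Liu]{Liu} H.~Liu, Self-duality in quantum $K$-theory, arXiv:1906.10824.

\bibitem[Lu1]{Lu1} G.~Lusztig, Hecke algebras and Jantzen's generic decomposition patterns, \emph{Adv. Math.} \textbf{37} (1980).

\bibitem[Lu2]{Lu2} G.~Lusztig, Equivariant $K$-theory and representations of Hecke algebras, \emph{Proc. Amer. Math. Soc.} \textbf{94} (1985).

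\bibitem[Mac]{Mac} I.~G.~Macdonald, \emph{Affine Hecke Algebras and Orthogonal Polynomials}, Cambridge Tracts in Math. \textbf{157}, Cambridge Univ. Press, 2003.

\bibitem[MNS]{MNS} T.~Maeno, S.~Naito, and D.~Sagaki, A presentation of the torus-equivariant quantum $K$-theory ring of flag manifolds of type $A$, Part I: the defining ideal, \emph{J. Lond. Math. Soc.} (2) \textbf{111} (2025).

\bibitem[MO]{MO} D.~Maulik and A.~Okounkov, Quantum groups and quantum cohomology, \emph{Ast\'erisque} \textbf{408} (2019).

\bibitem[Ok]{Ok} A.~Okounkov, Lectures on $K$-theoretic computations in enumerative geometry, \emph{IAS/Park City Math. Ser.} \textbf{24} (2017), 251--380.

\bibitem[OS]{OS} A.~Okounkov and A.~Smirnov, Quantum difference equation for Nakajima varieties, \emph{Invent. Math.} \textbf{229} (2022).

\bibitem[SSW]{SSW} J.~Sch\"urmann, C.~Simpson, and B.~Wang, A new generic vanishing theorem on homogeneous varieties and the positivity conjecture for triple intersections of Schubert cells, \emph{Compos. Math.} \textbf{161} (2025).

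\end{thebibliography}

\end{document}
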